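\documentclass[a4paper,twoside,10pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}

\begin{document}
\title[Topology of Small sub-Riemannian Balls]{Topology of Small sub-Riemannian Balls: a Comparison Theorem in Corank 1 and Counterexamples in Higher Corank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sub-Riemannian sphere consists of the endpoints of the extremals which remain optimal up to a given length. Whether small balls are homeomorphic to Euclidean ones is among the open problems listed in Montgomery's book. In the present paper we show that the answer is positive in corank 1 and negative in every higher corank. We construct a smooth structure of corank 2 on $\R^6$ with arbitrarily small disconnected spheres about the origin, and a smooth equiregular structure of step 3 on $\R^{12}$ with arbitrarily small noncontractible balls about the origin. If the center is allowed to tend to the origin, the same happens for polynomial structures. In corank 1 we prove that all small balls and spheres have the Euclidean topology, with no assumption on abnormal extremals. For a corank 1 structure defined by a magnetic field on a Riemannian manifold this holds up to the injectivity radius of that manifold, whatever the field is.
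\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a connected manifold of dimension $n$ and let $\cD\subset TM$ be a completely nonholonomic subbundle with a smooth Euclidean structure on its fibers. These data define a sub-Riemannian structure. Its \emph{corank} is $n-\operatorname{rank}\cD$. Let $\cD^j_q$ be the span at $q$ of the Lie brackets of length at most $j$ of sections of $\cD$. The structure is \emph{equiregular} if the dimensions of these spaces do not depend on $q$. Its \emph{step} is then the least $j$ with $\cD^j=TM$.

\subsection{Sub-Riemannian balls and spheres}
A curve $\gamma:[0,1]\to M$ of class $H^1$ is \emph{admissible} if it is tangent to $\cD$ almost everywhere. We call $E(\gamma)=\int_0^1|\dot\gamma|^2dt$ its \emph{energy}. The square of the distance $d(q,q')$ is the infimum of the energies of admissible curves from $q$ to $q'$. The distance is continuous, and the infimum is attained when the closed ball of the corresponding radius is compact (see \cite{ABB}). Put
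$$\cB(q,r)=\{d(q,\cdot)<r\},\quad \overline\cB(q,r)=\{d(q,\cdot)\le r\},\quad \cS(q,r)=\{d(q,\cdot)=r\}.$$
We say that the ball of radius $r$ about $q$ is \emph{standard} if the pair $\bigl(\overline\cB(q,r),\cS(q,r)\bigr)$ is homeomorphic to the pair formed by the closed unit ball of $\R^n$ and its boundary.

\subsection{Optimality of extremals and the shape of balls}
In Riemannian geometry short geodesics have no conjugate points, and small balls are standard because the exponential map is a local diffeomorphism at zero. For $\cD\ne TM$ this argument is not available. Li and Zelenko \cite{LZ} studied the loss of optimality for corank 1 structures with a transversal symmetry, i.e., for magnetic fields on Riemannian manifolds. They computed the curvature maps of the Jacobi curves introduced in \cite{ZL}. For uniform fields they estimated the number of conjugate points along an extremal through the curvature of the base and the field. Their estimates show conjugate points at arbitrarily small length as the charge grows.

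Such estimates concern one extremal at a time. The shape of a ball is the result of the competition between all extremals, normal and abnormal. In a Carnot group all balls are standard, since each orbit of the dilations, other than the origin, meets a sphere about the origin exactly once. The rescaled small balls of an equiregular structure converge to a ball in a Carnot group \cite{Bel}, but this convergence does not control their topology.

\subsection{Statement of the problem}
Are all sufficiently small balls about a given point standard? Are they at least contractible, and are small spheres connected? Can the admissible radius be estimated through curvature? The topology of small balls is one of the open problems in \cite[Chapter 10]{Mon}. Small spheres were studied by Baryshnikov \cite{Bar}, and recently Rizzi and Rovelli \cite{RR} treated the question under an index condition. To our knowledge the general problem has remained open. We give the following answers.
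\begin{enumerate}
\item There is a smooth structure of corank 2 on $\R^6$ such that, for arbitrarily small $r$, the sphere $\cS(0,r)$ is disconnected and the ball is not contractible. The distance from the origin has local maxima accumulating at the origin (Theorem \ref{main1}).
\item There is a smooth equiregular structure of step 3 on $\R^{12}$ such that, for arbitrarily small $r$, the ball $\cB(0,r)$ is not contractible and $\cS(0,r)$ is not homeomorphic to a sphere (Theorem \ref{main2}). It has the same infinite jet at the origin as a Carnot group.
\item Both phenomena occur for polynomial structures, with centers and radii tending to zero together (the same two theorems).
\item In corank 1 all small balls are standard, locally uniformly in the center (Theorem \ref{main3}). For the structures of \cite{LZ} the radius is bounded from below by the geometry of the base alone (Theorem \ref{comparison}).
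\end{enumerate}
One case is not settled here: we do not know whether a real analytic structure can have arbitrarily small nonstandard balls about a \emph{fixed} center.

The idea of the counterexamples is the following. Two coordinates $(a,z)$ are driven by two independent planar curves. The first curve moves them along the line $z=0$, and the second along a graph $z=F(a)$. The displacement grows faster than linearly with the energy, so an almost optimal trajectory spends almost all its energy on one of the two curves. Consequently, near its boundary the ball consists of two fins, along the line and along the graph. At depth $\tau$ their thickness is $O(\tau^{3/2})$. If the graph crosses the line transversally, the gap between the fins at distance $\tau$ from the crossing is of order $\tau$. So the fins enclose a cavity when the ball reaches the crossing point.

The description of sub-Riemannian geodesics by planar isoholonomic problems is classical \cite{Mon}. The second problem of section 2 is the problem on the Engel group, whose optimal synthesis was found by Ardentov and Sachkov \cite{AS}. We prove directly the few facts about it that we need.

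\section{Two isoholonomic problems in the plane}
Let $\cH$ be the Hilbert space of $H^1$ curves $w=(x,y):[0,1]\to\R^2$ with $w(0)=0$ and $\|w\|^2=E(w)=\int_0^1|\dot w|^2dt$. Both $\max|w|$ and the length of $w$ are at most $\|w\|$. We call $w$ \emph{closed} if $w(1)=0$. The integral over $w$ of a polynomial 1-form is a smooth function on $\cH$, weakly continuous on bounded sets. Hence the maxima below are attained. The letter $C$ denotes positive constants, which may change from line to line.

\subsection{The rotationally symmetric problem}
Let
$$\alpha=k|w|^2(x\,dy-y\,dx),\qquad P(w)=\int_w\alpha,$$
where $k$ is chosen so that the maximum of $P$ over closed curves with $E\le1$ equals $1$. By homogeneity and reflection,
\begin{equation}\label{Pbound}
|P(w)|\le E(w)^2\quad\text{for closed }w.
\end{equation}

\begin{lemma}\label{rot}
For each $p\in\{(\pm1,0),(0,\pm1)\}$ there is a closed curve $\gamma=(x_\gamma,y_\gamma)$ with $E(\gamma)=P(\gamma)=1$ and $x_\gamma^3\dot y_\gamma\not\equiv0$ such that the map $w\mapsto(w(1),P(w))$ is a submersion at $\gamma$ and, for $w$ near $\gamma$,
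\begin{equation}\label{Pexp}
E(w)=1+2p\cdot w(1)+\tfrac12\bigl(P(w)-1\bigr)+O(\|w-\gamma\|^2).
\end{equation}
\end{lemma}
\begin{proof}
Let $\gamma$ be a maximizer. It minimizes $E$ among closed curves with $P=1$. The submersion property follows from $\gamma(1)=0$ and $dP_\gamma(\gamma)=4$. By the Lagrange multiplier rule,
$$\langle\gamma,v\rangle=p\cdot v(1)+\nu\,dP_\gamma(v),\qquad v\in\cH,$$
for some $p$ and $\nu$. Taking $v=\gamma$ we get $\nu=\frac14$, and \eqref{Pexp} follows. Since $\alpha$ vanishes at the origin, integration by parts gives $\ddot\gamma=k|\gamma|^2(-\dot y_\gamma,\dot x_\gamma)$ and $p=\dot\gamma(1)$. Thus $\gamma$ is real analytic and has unit speed. Rotating $\gamma$ we obtain any unit vector $p$. If $x_\gamma^3\dot y_\gamma\equiv0$, then by analyticity $\gamma$ lies on a coordinate axis, which contradicts $P(\gamma)=1$.
\end{proof}

\subsection{The Engel problem}
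Let
$$A(w)=\int_w y\,dx,\qquad Q(w)=\kappa\int_w y^2dx,$$
where $\kappa$ is chosen so that the maximum of $Q$ over closed curves with $A=0$ and $E\le1$ equals $1$. This is possible because $\int y^2dx>0$ on the curve $y=\sin2\pi t$, $\dot x=-\cos4\pi t$. The maximizers will be called \emph{optimal loops}. Scaling them and reflecting $x\mapsto-x$, we see that
\begin{equation}\label{clock}
\text{any value $c$ of $Q$ is attained on a closed curve with $A=0$, $E=|c|^{2/3}$.}
\end{equation}

\begin{lemma}\label{engel1}
For every closed $w$ one has $4\pi|A(w)|\le E(w)$ and
\begin{equation}\label{Qbound}
|Q(w)|\le E(w)^{3/2}+CE(w)^{1/2}|A(w)|.
\end{equation}
\end{lemma}
\begin{proof}
The first statement is the isoperimetric inequality. For $A(w)=0$ the second follows from the choice of $\kappa$. In general we may assume that $E(w)=1$ and $|Q(w)|>1$. Then $\max y^2\ge1/\kappa$. Let $\bar y$ be the mean value of $y$ and $\sigma^2=\int_0^1(y-\bar y)^2dt$. As $y(0)=0$ and $|y(t)-y(t')|\le|t-t'|^{1/2}$, the number $\sigma$ is bounded from below by a positive constant. Replace $\dot x$ by $\dot x-A(w)(y-\bar y)/\sigma^2$. The new curve is closed and has $A=0$. Its norm and its value of $Q$ differ from those of $w$ by $O(|A(w)|)$. Hence $|Q(w)|\le(1+C|A(w)|)^3+C|A(w)|$, and it remains to note that $|A(w)|\le1$.
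\end{proof}

\begin{lemma}\label{engel2}
The map $w\mapsto(w(1),A(w),Q(w))$ is a submersion at every optimal loop $\gamma$. There is a linear form $\lambda_\gamma$ on $\R^2\times\R$ such that, for $w$ near $\gamma$,
\begin{equation}\label{Qexp}
E(w)=1+2\lambda_\gamma\bigl(w(1),A(w)\bigr)+\tfrac23\bigl(Q(w)-1\bigr)+O(\|w-\gamma\|^2).
\end{equation}
Moreover, there are $\eta>0$ and a finite set $\Gamma$ of optimal loops such that
\begin{equation}\label{kink}
\min_{\gamma\in\Gamma}\lambda_\gamma(u,A)\le-(2\pi+\eta)|A|-\eta|u|,\qquad(u,A)\in\R^2\times\R.
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $p\cdot v(1)+\mu\,dA_\gamma(v)+\nu\,dQ_\gamma(v)=0$ for all $v$. Taking $v=\gamma$ we get $\nu=0$. Since $\gamma$ is not constant, $dA_\gamma$ does not vanish on all closed $v$. So $\mu=0$ and $p=0$, which proves the submersion property. The multiplier rule now gives
$$\langle\gamma,v\rangle=p\cdot v(1)+\mu\,dA_\gamma(v)+\tfrac13dQ_\gamma(v),$$
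whence \eqref{Qexp} with $\lambda_\gamma=(p,\mu)$. Write $\gamma=(x,y)$. Integration by parts shows that $\gamma$ is smooth, has unit speed, $p=\dot\gamma(1)$, and the angle $\theta$ of $\dot\gamma$ satisfies $\dot\theta=-\mu-\frac23\kappa y$. As $y(1)=0$,
$$\lambda_\gamma=\bigl(\dot x(1),\dot y(1),-\dot\theta(1)\bigr).$$

Extend $\gamma$ periodically. The loop $\gamma(t_0+\cdot)-\gamma(t_0)$ is optimal for every $t_0$, because a translation does not change $A$ and $Q$ on a closed curve with $A=0$. In particular $\gamma$ is a smooth periodic curve. The loops $(x(t),-y(t))$ and $(-x(-t),y(-t))$ are optimal too. Therefore all the forms
$$\bigl(\dot x(t_0),\pm\dot y(t_0),\pm\dot\theta(t_0)\bigr),$$
with any $t_0$ and independent signs, are of the type $\lambda_{\gamma'}$ for an optimal loop $\gamma'$. Let $m(u,A)$ be their minimum at the point $(u,A)$, where $u=(u_1,u_2)$. Choosing the best signs and averaging over $t_0$, we get
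$$m(u,A)\le-|u_2|\int_0^1|\dot y|\,dt-|A|\int_0^1|\dot\theta|\,dt.$$
By Fenchel's theorem $\int_0^1|\dot\theta|\,dt\ge2\pi$, with equality only for simple convex curves. The latter have $A\ne0$, so here the inequality is strict. Since $Q(\gamma)=1$, we have $\dot y\not\equiv0$, and $\dot x$ takes both signs. Hence also $m(u,A)\le-c|u_1|$ for some $c>0$. A convex combination of the two estimates, with a small weight on the second, gives $m(u,A)\le-(2\pi+2\eta)|A|-2\eta|u|$ for some $\eta>0$. Approximating the compact set of forms by a finite subset we obtain \eqref{kink}.
\end{proof}

\section{Algorithm for constructing a cavity}
Both examples are structures on a vector space with two distinguished coordinates $(a,z)$, depending on a function $F(a)$. Put $\Lambda=4\max(k,\kappa)$; note that $k,\kappa\ge1$. For $0<\varepsilon\le1$ let $\cF_\varepsilon$ be the set of smooth functions $F$ on $\R$ such that
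$$F(0)=F(1)=0,\quad F>0\text{ on }[\tfrac12,1),\quad F'(1)<0,\quad|F'|\le\varepsilon\text{ on }[-\Lambda,\Lambda].$$
We write $d$ for the distance from the origin and
$$s=1-a,\qquad z_1(a)=0,\qquad z_2(a)=F(a).$$
The letters $i,j$ denote the indices $1,2$ in some order. The constants in $C$ and $O(\cdot)$ do not depend on $F\in\cF_1$. The construction consists of three steps.

{\bf Step 1 } We estimate $d$ from above on a linear subspace $\Sigma$ with coordinates $(\xi,a,z)$, $\xi\in\R^l$. The vector $\xi$ has two linear projections $\xi_1,\xi_2$ with $|\xi|\le|\xi_1|+|\xi_2|$. The estimate says that there are positive constants $\eta,C,R_0,\varepsilon_1$ such that, for $F\in\cF_{\varepsilon_1}$ and $i=1,2$,
\begin{equation}\label{U}
d^2(\xi,a,z)\le1-\frac s4-\eta|\xi_i|+C|\xi|^2+C|z-z_i(a)|^{2/3}
\end{equation}
whenever $s\ge0$ and the numbers $|\xi|$, $s$, $|z-z_i(a)|$ are at most $R_0$. It produces a sphere inside the unit ball.

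\begin{lemma}\label{box}
Assume \eqref{U}. There are $R\in(0,\frac12]$ and $\varepsilon_0>0$ such that, for all $F\in\cF_{\varepsilon_0}$, one has $d\le1$ on the boundary in $\Sigma$ of the topological $(l+2)$-ball
$$\Omega=\{|\xi|\le R,\ \ 1-R\le a\le1,\ \ 0\le z\le F(a)\}.$$
\end{lemma}
\begin{proof}
With the constants of \eqref{U}, choose $R\le\min(R_0,\frac12)$ and then $\varepsilon_0\le\min(\varepsilon_1,1)$ so that
$$CR\le\frac\eta4,\qquad C(4C)^{2/3}R^{1/3}\le\frac\eta4,\qquad C(\varepsilon_0R)^{2/3}\le\min(1,\eta)\frac R4.$$
On $\Omega$ we have $|z-z_i(a)|\le\varepsilon_0s$ for both $i$. Applying \eqref{U} with an index for which $|\xi_i|\ge|\xi|/2$, we get
\begin{equation}\label{star}
d^2\le1-\frac s4-\frac\eta4|\xi|+C(\varepsilon_0s)^{2/3}\quad\text{on }\Omega.
\end{equation}
This gives $d\le1$ on the faces $s=R$ and $|\xi|=R$. At any other boundary point $z=z_i(a)$ for some $i$. If $s\ge4C|\xi|^2$, then \eqref{U} for this $i$ gives $d\le1$. Otherwise $Cs^{2/3}\le C(4C)^{2/3}|\xi|^{4/3}\le\eta|\xi|/4$, and we use \eqref{star} again.
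\end{proof}

{\bf Step 2 } For small $\tau>0$ the point
$$q_\tau=\bigl(0,\ 1-\tau,\ \tfrac12F(1-\tau)\bigr)\in\Sigma$$
lies in the interior of $\Omega$, halfway between the two fins. Note that $F(1-\tau)\ge c\tau$ with $c=c(F)>0$. We estimate $d$ from below at $q_\tau$, and along a set through $q_\tau$ linked with $\partial\Omega$.

{\bf Step 3 } We pass to small scales. In each example the coordinates $a$ and $z$ have weights $\mu$ and $\nu$ with $2\mu>\nu$, in the following sense. For any smooth $G$, any $a_0$ and any $\sigma>0$, a weighted dilation followed by the translation by $a_0$ in $a$ maps the structure defined by
$$F(a)=\sigma^{-\nu}\bigl(G(a_0+\sigma^\mu a)-G(a_0)\bigr)$$
onto the structure defined by $G$, and multiplies distances by $\sigma$. We use two functions:
$$G_{\rm flat}(a)=e^{-1/a^2}\sin(\pi\ln|a|),\quad G_{\rm flat}(0)=0;\qquad G_{\rm pol}(a)=-a^2.$$
For $G_{\rm flat}$ take $a_0=0$ and $\sigma^\mu=e^{-m}$. This function is smooth and flat at zero, so $F\in\cF_{\varepsilon_0}$ for all large odd $m$. For $G_{\rm pol}$ take $a_0=-\sigma^\mu/2$. Then $F(a)=\sigma^{2\mu-\nu}a(1-a)$, which belongs to $\cF_{\varepsilon_0}$ for all small $\sigma$. Thus a property of the balls about the origin with radii slightly greater than $1$, valid for all $F\in\cF_{\varepsilon_0}$, holds for arbitrarily small balls of these two structures. Their center is the origin for $G_{\rm flat}$ and tends to the origin for $G_{\rm pol}$.

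\section{Corank 2 structures with disconnected spheres}
Consider $\R^6$ with coordinates $w_1=(x_1,y_1)$, $w_2=(x_2,y_2)$, $a$, $z$. Let $\alpha_i$ be the form $\alpha$ in the variables $w_i$ and let $\beta=x_1^3x_2^3(dy_1+dy_2)$. Define the distribution by
\begin{equation}\label{ex1}
da=\alpha_1+\alpha_2,\qquad dz=F'(a)\alpha_2+\beta,
\end{equation}
and the metric by $|dw_1|^2+|dw_2|^2$. Let $X_i,Y_i$ be the horizontal lifts of $\partial_{x_i},\partial_{y_i}$. Then
$$[X_1,Y_1]=4k|w_1|^2\partial_a+3x_1^2x_2^3\partial_z.$$
Two more brackets with $Y_1$ give $8k\partial_a$, and two with $X_1$ give $8k\partial_a+6x_2^3\partial_z$. Three brackets of $x_2^3\partial_z$ with $X_2$ give $6\partial_z$. So the distribution is completely nonholonomic for every smooth $F$. The weights of $(w_1,w_2,a,z)$ are $(1,1,4,7)$.

\begin{theor}\label{main1}
Consider the structure \eqref{ex1} with $F=G_{\rm flat}$. There is a sequence of nonempty open intervals $I_m$ tending to zero such that, for every $r\in I_m$, the sphere $\cS(0,r)$ is disconnected and both $\cB(0,r)$ and $\overline\cB(0,r)$ have nonzero homology $H_5$. The function $d(0,\cdot)$ has local maxima arbitrarily close to the origin.

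For $F=G_{\rm pol}$ the same statements on spheres and balls hold with the center $0$ replaced by suitable points $q_m\to0$.
\end{theor}
\begin{proof}
We follow section 3 with $\Sigma=\R^6$. Here $\xi=(\xi_1,\xi_2)$ is the value of $(w_1,w_2)$. Let $F\in\cF_1$. An admissible curve from the origin is given by a pair $w_1,w_2\in\cH$. Its energy is $E_1+E_2$, where $E_i=E(w_i)$, and $a(1)=P(w_1)+P(w_2)$. If $E_1+E_2\le2$, then $|a(t)|\le\Lambda$. On the distribution $F'(a)\alpha_2=dF(a)-F'(a)\alpha_1$. Therefore, for both orders of $i,j$,
\begin{equation}\label{z1}
z(1)=z_i(a(1))+\int\beta+O(E_j^2),\qquad\int\beta=O(E_j^{3/2}).
\end{equation}

{\bf Step 1 } Fix $i$ and a point $(\xi,a,z)$ as in \eqref{U}. Choose $p$ in Lemma \ref{rot} so that $2p\cdot\xi_i\le-|\xi_i|$, and let $\gamma$ be the corresponding curve. For each of the four curves fix a smooth function $\varphi$ with $\varphi(0)=\varphi(1)=0$ and $\int_0^1x_\gamma^3\dot y_\gamma\varphi^3dt=1$. For small $h\in\R$ put
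$$w_j(t)=t\xi_j+h(\varphi(t),0),\qquad N=|\xi|+|h|.$$
Then $\|w_j\|\le CN$ and $P(w_j)=O(N^4)$. By the submersion property there is $w_i$, depending continuously on $h$, such that
$$w_i(1)=\xi_i,\qquad P(w_i)=a-P(w_j),\qquad\|w_i-\gamma\|\le C(|\xi|+s+N^4).$$
The resulting admissible curve ends over $(\xi,a)$. By \eqref{z1},
$$z(1)=z_i(a)+h^3+O\bigl(|\xi|N^2+(s+N)N^3\bigr).$$
Let $H=K\bigl(|\xi|+|z-z_i(a)|^{1/3}\bigr)$. Take the constant $K\ge2$ large and then $R_0$ small. For $|h|\le H$ the error term is then at most $H^3/2$, while $|z-z_i(a)|\le H^3/2$. By the intermediate value theorem, $z(1)=z$ for some $h\in[-H,H]$. For this $h$ we have $E_j\le CH^2$ and, by \eqref{Pexp},
$$E_i\le1-|\xi_i|-\frac s2+C(|\xi|^2+s^2+H^4).$$
For small $R_0$ the sum of these estimates gives \eqref{U}.

{\bf Step 2 } Let $F\in\cF_{\varepsilon_0}$. We claim that $d^2(q_\tau)>1+\tau$ for small $\tau$. Otherwise $q_\tau$ is reached with $E_1+E_2\le1+\tau$ and with both $w_1,w_2$ closed. By \eqref{Pbound},
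$$1-\tau\le E_1^2+E_2^2\le(1+\tau)^2-2E_1E_2.$$
If $E_i\ge E_j$, it follows that $E_i\ge\frac12$ and $E_j=O(\tau)$. Then \eqref{z1} gives $z(1)-z_i(1-\tau)=O(\tau^{3/2})$. But at $q_\tau$ this difference has absolute value $\frac12F(1-\tau)\ge c\tau/2$. This proves the claim.

Fix such a $\tau<R$ and let $1<r^2<1+\tau$. By Lemma \ref{box} the open and the closed ball of radius $r$ contain $\partial\Omega$, and they do not contain the interior point $q_\tau$ of $\Omega$. Hence $\partial\Omega$ is not homologous to zero in either of them. The sphere $\cS(0,r)$ misses $\partial\Omega$. It meets the interior of $\Omega$, by continuity of $d$. It also meets the complement of $\Omega$, which is connected and contains both the origin and points with $d>r$. So the sphere is disconnected. Finally, the maximum of $d$ on $\Omega$ is attained at an interior point.

Step 3 of section 3 completes the proof.
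\end{proof}

\begin{remark}
The curves $(w_1,w_2)=(\gamma,0)$ and $(0,\gamma)$ are minimizers to the crossing point $(0,1,0)$ of the fins. By \eqref{z1} the function $z(1)-z_i(a(1))$ is stationary at them. So these minimizers are abnormal, and they lie outside the set of extremals on which the curvature maps of \cite{LZ,ZL} are defined.
\end{remark}

\section{Equiregular structures of step 3}
Consider $\R^{12}$ with coordinates $w_m=(x_m,y_m)$ and $A_m$ for $m=1,2,3$, and $b,a,z$. Define the distribution by
\begin{equation}\label{ex2}
\begin{aligned}
dA_m&=y_m\,dx_m,&da&=\kappa y_1^2dx_1+\kappa y_2^2dx_2,\\
db&=x_2\,dx_1,&dz&=\kappa F'(a)y_2^2dx_2+\kappa y_3^2dx_3,
\end{aligned}
\end{equation}
and the metric by $\sum_m|dw_m|^2$. Put $V_1=\partial_a$, $V_2=\partial_a+F'(a)\partial_z$, $V_3=\partial_z$. Up to sign, the only nonzero brackets of the horizontal lifts $X_m,Y_m$ are
$$[Y_m,X_m]=\partial_{A_m}+2\kappa y_mV_m,\qquad[X_2,X_1]=\partial_b+\kappa^2y_1^2y_2^2[V_2,V_1].$$
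Moreover $[Y_m,[Y_m,X_m]]=2\kappa V_m$. So the dimensions of $\cD,\cD^2,\cD^3$ are $6,10,12$ at every point. The coordinate $b$ serves only to ensure this. The weights of $(w_m,A_m,b,a,z)$ are $(1,2,2,3,3)$.

\begin{theor}\label{main2}
Consider the equiregular structure \eqref{ex2} of step 3 with $F=G_{\rm flat}$. There is a sequence of nonempty open intervals $I_m$ tending to zero such that, for every $r\in I_m$, both $\cB(0,r)$ and $\overline\cB(0,r)$ have nonzero homology $H_6$, and $\cS(0,r)$ is not homeomorphic to $S^{11}$.

For $F=G_{\rm pol}$ the same holds with the center $0$ replaced by suitable points $q_m\to0$.
\end{theor}
\begin{proof}
Let
$$\Sigma=\{w_3=0,\ A_3=0,\ b=0,\ A_1=A_2\}.$$
On $\Sigma$ denote the values of $w_1,w_2$ by $u_1,u_2$ and the common value of $A_1,A_2$ by $A$. Put $\xi=(u_1,u_2,A)\in\R^5$ and $\xi_i=(u_i,A)$.

Let $F\in\cF_\varepsilon$. An admissible curve from the origin is given by $w_1,w_2,w_3\in\cH$, with energies $E_1,E_2,E_3$, and $a(1)=Q(w_1)+Q(w_2)$. If $E_1+E_2\le2$, then $|a(t)|\le\Lambda$. As in \eqref{z1}, for both orders of $i,j$,
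\begin{equation}\label{z2}
\bigl|z(1)-z_i(a(1))-Q(w_3)\bigr|\le\varepsilon\kappa E_j^{3/2}.
\end{equation}
The expression on the left does not depend on $w_3$.

{\bf Step 1 } Fix $i$ and a point $(\xi,a,z)$ as in \eqref{U}, and put $N=|\xi|+s$. Choose $\gamma\in\Gamma$ realizing the minimum in \eqref{kink} at $\xi_i$. Consider the map
$$\Phi(w_i,w_j)=\Bigl(w_i(1),\ A(w_i),\ Q(w_1)+Q(w_2),\ w_j(1),\ \int x_2\,dx_1\Bigr)\in\R^7.$$
For $w_i=\gamma$ and closed $w_j$, its last component is the linear functional $\ell(w_j)=\pm\int_0^1x_j\dot x_\gamma\,dt$, which is not identically zero. Together with Lemma \ref{engel2}, this shows that $\Phi$ is a submersion at $(\gamma,0)$.

Let $c^\pm\in\cH$ be circles of radius $1$, traversed once at constant speed, with $A(c^\pm)=\pm\pi$. Rotation by $\pi$ about the origin changes the sign of $\ell(c^\pm)$. So we can rotate each circle to achieve $\ell(c^\pm)=0$. For $\rho\in\R$ put $c_\rho=|\rho|c^{\operatorname{sign}\rho}$. Then
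$$A(c_\rho)=\pi\rho|\rho|,\qquad\|c_\rho\|=2\pi|\rho|,\qquad\Phi(\gamma,c_\rho)=\bigl(0,0,1+O(|\rho|^3),0,0\bigr).$$
By the implicit function theorem, for small $N$ and $\rho$ there are curves $w_i,w_j$, depending continuously on $\rho$, such that
$$\Phi(w_i,w_j)=(u_i,A,a,u_j,0),\qquad\|w_i-\gamma\|+\|w_j-c_\rho\|\le C(N+|\rho|^3).$$
For these curves
$$A(w_j)=\pi\rho|\rho|+O(|\rho|N+N^2+\rho^4).$$
By the intermediate value theorem, $A(w_j)=A$ for some $\rho$ with $|\rho|\le C(\sqrt{|A|}+N)$. Put $\delta=N\sqrt{|A|}+N^2$ and recall that $|A|\le N$. For this $\rho$ we get $\pi\rho^2=|A|+O(\delta)$ and $|\rho|^3=O(N)$. Hence
$$E_j\le(2\pi|\rho|+CN)^2\le4\pi|A|+C\delta,\qquad|Q(w_j)|\le\kappa E_j^{3/2}\le C\delta.$$
Since $Q(w_i)-1=-s-Q(w_j)$, relations \eqref{Qexp} and \eqref{kink} give
$$E_i\le1-\frac{2s}3-(4\pi+2\eta)|A|-2\eta|u_i|+C\delta.$$
Note that the terms $4\pi|A|$ cancel in $E_i+E_j$.

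By \eqref{clock} we can choose a closed $w_3$ with $A(w_3)=0$ so that $z(1)=z$. By \eqref{z2} its energy satisfies
$$E_3\le|z-z_i(a)|^{2/3}+(\varepsilon\kappa)^{2/3}E_j.$$
The curve now ends at the given point of $\Sigma$. Choose $\varepsilon_1$ so that $4\pi(\varepsilon_1\kappa)^{2/3}\le\eta/2$ and let $\varepsilon\le\varepsilon_1$. Add the three estimates and use $C\delta\le\frac\eta2|A|+C'N^2$. We obtain
$$d^2\le1-\frac{2s}3-\eta(|A|+|u_i|)+C'N^2+|z-z_i(a)|^{2/3},$$
which implies \eqref{U} for small $R_0$.

{\bf Step 2 } Let $F\in\cF_{\varepsilon_0}$ and let $\tau$ be small. Choose a continuous function $\zeta$ on $\R$ such that $\zeta\ge\frac12F(1-\tau)$ everywhere, with equality on $[-\tau,\tau]$, and $\zeta=\Lambda$ outside $(-2\tau,2\tau)$. Define
$$\Psi:\R^{12}\to\R^7,\qquad\Psi=\bigl(w_1,\ w_2,\ A_2,\ a-1+\tau,\ z-\zeta(A_1)\bigr).$$
We claim that $\Psi$ does not vanish on the set $\{d^2\le1+\tau\}$.

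Suppose that a curve with $E_1+E_2+E_3\le1+\tau$ ends at a zero of $\Psi$. Then $w_1,w_2$ are closed and $A(w_2)=0$. Also $|z(1)|<\Lambda$, so $|A(w_1)|\le2\tau$. By \eqref{Qbound},
$$1-C\tau\le E_1^{3/2}+E_2^{3/2}.$$
Let $E_i\ge E_j$. Then $E_i\ge\frac12$ and
$$E_1^{3/2}+E_2^{3/2}\le(E_1+E_2)^{3/2}-\tfrac12E_i^{1/2}E_j.$$
It follows that $E_j=O(\tau)$ and $E_3=O(\tau)$. Hence, by \eqref{z2},
\begin{equation}\label{thin}
z(1)=z_i(1-\tau)+O(\tau^{3/2}).
\end{equation}
If $i=1$, this contradicts $z(1)\ge\frac12F(1-\tau)\ge c\tau/2$. Let $i=2$. Then $Q(w_1)=O(\tau^{3/2})$, so
$$E_2^{3/2}\ge Q(w_2)\ge1-\tau-O(\tau^{3/2}).$$
For small $\tau$ this gives $E_2\ge1-\tau$, and therefore $E_1\le2\tau$. By the isoperimetric inequality $|A(w_1)|<\tau$. Thus $z(1)=\frac12F(1-\tau)$, which again contradicts \eqref{thin}. The claim is proved.

Fix such a $\tau<R$ and let $1<r^2<1+\tau$. The restriction of $\Psi$ to $\Sigma$ is a homeomorphism onto $\R^7$ sending $q_\tau$ to $0$. So the composition
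$$\partial\Omega\subset\cB(0,r)\subset\overline\cB(0,r)\stackrel{\Psi}{\longrightarrow}\R^7\setminus\{0\}$$
induces an isomorphism on $H_6\cong\mathbb Z$. Hence both balls have $H_6\ne0$. The open ball is bounded, and it is open and closed in the complement of $\cS(0,r)$. If this sphere were homeomorphic to $S^{11}$, then by Alexander duality its complement in $S^{12}=\R^{12}\cup\{\infty\}$ would have $H_6=0$. This is a contradiction.

Step 3 of section 3 completes the proof.
\end{proof}

\begin{remark}
For $F=0$ the structure \eqref{ex2} is a Carnot group, so all its balls are standard. For $F=G_{\rm flat}$ it has the same infinite jet at the origin. Thus no invariants determined by the jet at the center, such as the curvature maps and all their derivatives, decide whether small balls are contractible.
\end{remark}

\begin{cor}
Structures with arbitrarily small noncontractible balls about a fixed point exist in every corank at least $2$. Equiregular ones exist in every step at least $3$.
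\end{cor}
\begin{proof}
In a product of two structures the squares of the distances add. So a ball of the product retracts onto the ball of the same radius in a factor. Multiply the structure of Theorem \ref{main1} by Heisenberg groups, and that of Theorem \ref{main2} by a Carnot group of the required step.
\end{proof}

\section{Comparison Theorems in corank 1}
In this section we show that corank 2 in Theorem \ref{main1} cannot be lowered. We start with a general statement.

Assume that $\overline\cB(q,r)$ is compact and lies in a domain identified with an open subset of $\widetilde M\times\R$, where $\dim\widetilde M=n-1$. Denote the points of this product by $(x,z)$. Let $\cP(x)$ be the space, with the $H^1$ topology, of admissible curves from $q$ with $E\le r^2$ which end over $x$. Let $\cP^\circ(x)$ be its subset where $E<r^2$.

\begin{prop}\label{graphs}
Suppose that $K=\{x:\cP(x)\ne\emptyset\}$ is homeomorphic to a closed $(n-1)$-ball and that
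\begin{enumerate}
\item for $x\in\partial K$ the space $\cP(x)$ consists of one curve;
\item for $x\in\operatorname{int}K$ the space $\cP^\circ(x)$ is connected and dense in $\cP(x)$.
\end{enumerate}
Then the ball of radius $r$ about $q$ is standard.
\end{prop}
\begin{proof}
The set $\cB(q,r)$ is open, so it lies over $\operatorname{int}K$. By (2) its fiber over $x\in\operatorname{int}K$ is a nonempty open interval $(z^-(x),z^+(x))$, and the fiber of $\overline\cB(q,r)$ is the closure of this interval. By (1) the fiber of $\overline\cB(q,r)$ over $x\in\partial K$ is one point, which we denote by $z^-(x)=z^+(x)$.

Compactness of the closed ball implies that $z^+$ and $-z^-$ are upper semicontinuous on $K$. Since $z^-\le z^+$, both functions are then continuous at the points of $\partial K$. Openness of $\cB(q,r)$ implies that $z^+$ and $-z^-$ are lower semicontinuous on $\operatorname{int}K$. So $z^\pm$ are continuous. If $\psi$ is a homeomorphism of $K$ onto the unit ball of $\R^{n-1}$, then
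$$(x,z)\longmapsto\Bigl(\psi(x),\ \sqrt{1-|\psi(x)|^2}\ \frac{2z-z^+(x)-z^-(x)}{z^+(x)-z^-(x)}\Bigr),$$
with the last component equal to zero over $\partial K$, is the required homeomorphism.
\end{proof}

\begin{theor}\label{main3}
For any smooth sub-Riemannian structure of corank 1, every point has a neighborhood $U$ and a number $r_0>0$ such that the balls of radius $r<r_0$ about all points of $U$ are standard.
\end{theor}
\begin{proof}
Take local coordinates $(x,z)\in\R^{n-1}\times\R$ with $\partial_z$ transversal to $\cD$. Then $\cD$ is given by an equation $dz=\sum_mf_m(x,z)\,dx_m$, and the metric by a positive definite matrix $g(x,z)$ in the variables $dx$. An admissible curve from $q$ is determined by $u=\dot x\in L^2([0,1],\R^{n-1})$. For small $u$ it depends smoothly on $(q,u)$ as an element of $C^0$. Hence its energy
$$E_q(u)=\int_0^1g(x(t),z(t))\bigl(u(t),u(t)\bigr)\,dt$$
is a smooth function of $(q,u)$. Its second differential in $u$ at $u=0$ is the positive definite form $2\int_0^1g(q)(v,v)\,dt$. So there are a neighborhood $U$ and a ball $W\subset L^2$ about zero such that $E_q$ is strictly convex on $W$ for all $q\in U$. Shrink $U$ and choose $r_0$ so that, for $q\in U$ and $r<r_0$, the closed ball $\overline\cB(q,r)$ is a compact subset of the chart and every curve from $q$ with energy at most $r^2$ has $u\in W$.

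The set $\{u\in W:E_q(u)\le r^2\}$ is convex, and the open convex set $\{E_q<r^2\}$ is dense in it. The $x$-component of the endpoint, $x(q)+\int_0^1u\,dt$, is a surjective \emph{affine} function of $u$. Therefore $K$ is a compact convex body, and its interior is the image of $\{E_q<r^2\}$. For $x\in\partial K$ the energy equals $r^2$ on the convex set $\cP(x)$, so this set is a point by strict convexity. For $x\in\operatorname{int}K$ the set $\cP^\circ(x)$ is convex and nonempty. It is dense in $\cP(x)$, as one sees by moving along a segment towards one of its points. Proposition \ref{graphs} applies.
\end{proof}

Now let us turn to the structures with a transversal symmetry considered in \cite{LZ}. Let $\operatorname{pr}:M\to\widetilde M$ be a principal $\R$-bundle over a complete Riemannian manifold. Let $\cD$ be the horizontal distribution of a connection, with the metric lifted from $\widetilde M$. The curvature form of the connection is the magnetic field. We assume only that $\cD$ is completely nonholonomic, so the field may be nonuniform, degenerate, and zero at some points.

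\begin{theor}\label{comparison}
The ball of radius $r$ about $q\in M$ is standard whenever $r$ is less than the injectivity radius of $\widetilde M$ at $\operatorname{pr}(q)$.
\end{theor}
\begin{proof}
The bundle is trivial, and closed balls in $M$ are compact because $\widetilde M$ is complete. Admissible curves from $q$ are identified with $H^1$ curves in $\widetilde M$ from $x_0=\operatorname{pr}(q)$, with the same energy. So $K$ is the closed Riemannian ball of radius $r$ about $x_0$, which is a topological ball. For $x\in\partial K$ the space $\cP(x)$ consists of the unique minimizing geodesic.

Let $x\in\operatorname{int}K$. The minimizing geodesic is the only critical point of the energy in $\cP(x)$, and it belongs to $\cP^\circ(x)$. On the space of $H^1$ curves with fixed endpoints the energy satisfies the Palais--Smale condition (see \cite[Chapter 2]{Kl}). Hence the negative gradient trajectory of any other curve of $\cP(x)$ enters $\cP^\circ(x)$ immediately, stays there, and accumulates at this geodesic. So $\cP^\circ(x)$ is dense and connected, and Proposition \ref{graphs} applies.
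\end{proof}

Combining this with Klingenberg's estimate of the injectivity radius and the Cartan--Hadamard theorem \cite{Kl}, we get the following

\begin{cor}
Suppose that the sectional curvature of $\widetilde M$ is at most $\mathfrak C$, and let $L$ be the infimum of the lengths of nonconstant geodesic loops at $\operatorname{pr}(q)$. Then, for every magnetic field as above, the following statements hold.
\begin{enumerate}
\item If $\mathfrak C>0$, the balls about $q$ of radius $r<\min\{\pi/\sqrt{\mathfrak C},L/2\}$ are standard.
\item If $\mathfrak C\le0$ and $\widetilde M$ is simply connected, the balls of all radii are standard.
\end{enumerate}
\end{cor}

\end{document}
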